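# A remark about twisted Hilbert spaces

Claude

*Autonomous unpublished manuscript*

*In this note we construct an extension of a Hilbert space by a Hilbert space on which every operator is a multiple of the identity plus a strictly singular operator, and which fails the approximation property.*

A Banach space $Z$ is a *twisted Hilbert space* if it has a closed subspace $H$ such that $H$ and $Z/H$ are both isomorphic to Hilbert spaces. It is *indecomposable* if it is not the direct sum of two closed infinite dimensional subspaces. Enflo, Lindenstrauss and Pisier [ELP] found the first twisted Hilbert space that is not Hilbertian. The space $Z_2$ of Kalton and Peck [KP] followed, and Kalton's theory of centralizers [K] gave many more (see the book [CC]).

These classical examples have many projections. The first is an $\ell_2$-sum of finite dimensional spaces, and a centralizer on $\ell_2$ produces a space with an unconditional decomposition into planes. Two basic questions remained. Must an infinite dimensional twisted Hilbert space be decomposable? Must it have the approximation property? As far as we know both were open; we have not traced who first asked them. The companion question of self-duality was recently answered in the negative by Castillo and Corrêa [CCo], and complex structures are studied in [CCFM].

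Outside this class much is known. The first indecomposable space is due to Gowers and Maurey [GM]. Such a space can be uniformly convex [F], or reflexive and contain $\ell_2$ [AR]. The approximation property, which fails in general [E], can fail in an asymptotically Hilbertian space [CGJ]. We shall answer both questions in the negative with a single space.

Our starting point is Maurey's use in [M] of the almost orthogonal asymptotic sets of Odell and Schlumprecht [OS]. Maurey attaches one density $zz^*$ in $\ell_1$ to a *couple* $(z,z^*)$ and runs their construction on the densities, so that a single set controls both members of the couple. We do the same for a vector $x$ and its image $w$ under an unknown operator, with the density $x^2+w^2$. The coding of Maurey and Rosenthal [MR], used as in [GM], then gives a set of "special" vectors. In every block subspace, the non-scalar part of the operator sends some of them to vectors almost orthogonal to the whole set. We twist $\ell_2$ by a map that is large on special vectors and small on vectors almost orthogonal to them. A finite dimensional version of the same twisting, with a trace argument in the manner of [E] and [D], destroys the approximation property.

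Scalars are real. We write $B(X)$ and $S(X)$ for the unit ball and sphere of $X$, and $c_{00}$ for the span of the unit vectors $(e_g)$ of $\ell_2$. Absolute values, squares and inequalities between sequences are taken pointwise. Successive vectors, and vectors supported after $N$, have their usual meaning.

Call a map $\Omega:c_{00}\to\ell_2$ *$\kappa$-symmetric* if $\Omega(ax)=a\,\Omega x$ for all scalars $a$ and
$$|\langle\Omega x,y\rangle-\langle x,\Omega y\rangle|\le\kappa\|x\|\,\|y\|\qquad(x,y\in c_{00}).$$
Testing against $y\in c_{00}$ shows that such a map satisfies
$$\Big\|\Omega\Big(\sum_s x_s\Big)-\sum_s\Omega x_s\Big\|\le2\kappa\sum_s\|x_s\|.\tag{1}$$

A $1$-symmetric map gives a twisted Hilbert space, by the construction of [KP] and [KS]. For $\xi=(y,x)$ and $\xi'=(y',x')$ in $\ell_2\times c_{00}$ put
$$\rho(\xi)=\|y-\Omega x\|+\|x\|,\qquad\omega(\xi,\xi')=\langle y,x'\rangle-\langle x,y'\rangle,$$
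and $\|\xi\|=\sup\{|\omega(\xi,\xi')|;\ \rho(\xi')\le1\}$. We have
$$\omega(\xi,\xi')=\langle y-\Omega x,x'\rangle-\langle x,y'-\Omega x'\rangle+\big(\langle\Omega x,x'\rangle-\langle x,\Omega x'\rangle\big),$$
so $\|\xi\|\le\rho(\xi)$. The choices $\xi'=(y',0)$ and $\xi'=(\Omega x',x')$ give $\|x\|\le\|\xi\|$ and $\|y-\Omega x\|\le2\|\xi\|$. Let $Z(\Omega)$ be the completion for this norm, and set $jy=(y,0)$ and $q(y,x)=x$.

The map $j$ is an isometry. Since $\|(\Omega x,x)\|=\|x\|$, the map $q$ extends to a quotient map onto $\ell_2$. Its kernel is $j\ell_2$: if $(y_n,x_n)\to\xi$ and $q\xi=0$, then $j(y_n-\Omega x_n)\to\xi$. Thus $Z(\Omega)$ is a separable twisted Hilbert space, and in particular it is reflexive.

A *lift* of $x$ is a vector $\xi$ with $q\xi=x$. By reflexivity every $x$ has a lift of norm $\|x\|$. Every lift of a vector $x\in c_{00}$ has the form
$$\xi=(\Omega x+b,\,x),\qquad\|b\|\le2\|\xi\|.\tag{2}$$
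The form $\omega$ extends to $Z(\Omega)$ with norm at most $3$, and $\omega(jy,\xi)=\langle y,q\xi\rangle$. The map $\xi'\mapsto\omega(\cdot,\xi')$ is bounded below and its range separates points, so it identifies $Z(\Omega)$ with its dual.

Our symmetric maps all come from the following statement. The formula is a variant of the operators attached to real interpolation by Jawerth, Rochberg and Weiss [JRW]. For a nonempty set $\mathcal D\subset B(\ell_2)$ write $[p]_{\mathcal D}=\sup\{|\langle p,z\rangle|;\ z\in\mathcal D\}$.

**Proposition.** *Given $\mathcal D$, a number $M>0$ and an integer $\mu\ge1$, there is a $(2M/\mu)$-symmetric map $\Gamma=\Gamma(\mathcal D,M,\mu)$ such that $\Gamma z=Mz$ for every unit vector $z\in\mathcal D\cap c_{00}$, and for every $p\in c_{00}$,*
$$\|\Gamma p\|\le M\|p\|,\qquad\|\Gamma p\|^2\le M^2\,2^\mu\,\|p\|\,[p]_{\mathcal D}.$$

Let $K$ be the closed absolutely convex hull of $\mathcal D$, and let $P_t$ be the nearest point map onto $tK$. We take
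$$\Gamma x=\frac M\mu\sum_{s=1}^{\mu}P_{2^s\|x\|}\,x .$$
This map is homogeneous, and $\Gamma z=Mz$ for unit vectors of $\mathcal D$. Put $\gamma_t(y)=\langle y-P_ty,P_ty\rangle$. The variational inequality for nearest points and the symmetry of $K$ give
$$|\langle y-P_ty,c\rangle|\le\gamma_t(y)\qquad(c\in tK).\tag{3}$$
In particular $\|P_ty\|^2\le\langle y,P_ty\rangle\le t[y]_{\mathcal D}$, from which both bounds on $\Gamma p$ follow.

If $c\in\frac t2K$, then (3) applied to $2c$ yields
$$\|y-c\|^2\ge\|y-P_ty\|^2+2\langle y-P_ty,P_ty-c\rangle\ge\|y-P_ty\|^2+\gamma_t(y).$$
Hence $\gamma_t(y)\le d(y,\frac t2K)^2-d(y,tK)^2$, and therefore $\sum_s\gamma_{2^s}(y)\le\|y\|^2$. By (3) again,
$$|\langle P_tx,y\rangle-\langle x,P_ty\rangle|=|\langle P_tx,y-P_ty\rangle-\langle x-P_tx,P_ty\rangle|\le\gamma_t(y)+\gamma_t(x).$$
Summing over $t=2,4,\dots,2^\mu$ for unit vectors $x,y$ proves the Proposition. Note that $\Gamma$ vanishes on vectors orthogonal to $\mathcal D$.

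We can now state our main result.

**Theorem 1.** *There is a separable infinite dimensional twisted Hilbert space $Z$ without the approximation property, on which every operator has the form $\lambda I+S$ with $S$ strictly singular.*

If $P$ is a projection on $Z$, then $P$ or $I-P$ is strictly singular, hence of finite rank. So $Z$ is indecomposable, and is not isomorphic to its square. Every operator on $Z$ is strictly singular or Fredholm of index zero ([LT], 2.c.10), so $Z$ is isomorphic to none of its proper subspaces. No operator satisfies $T^2=-I$, so $Z$ has no complex structure. We shall prove a more precise statement.

**Theorem 2.** *There is a $1$-symmetric map $\Omega$ such that $Z=Z(\Omega)$ has the following properties.*

*(i) The quotient map $q$ is strictly singular.*

*(ii) For every operator $T$ on $Z$ there is a scalar $\lambda$ such that $(T-\lambda I)j$ and $q(T-\lambda I)$ are compact.*

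*(iii) $Z$ fails the approximation property.*

Theorem 1 follows. By (i), every infinite dimensional subspace contains a normalized weakly null sequence $(\xi_i)$ with $q\xi_i\to0$. Then $\xi_i-jy_i\to0$ for a weakly null sequence $(y_i)$, so $(T-\lambda I)\xi_i\to0$ by (ii).

The map $\Omega$ is a sum of two series, the first of which serves only for (iii). Cut $\mathbb N$ into successive intervals $E_i$ of cardinality $d_i=2^{2^{i+13}}$, $i\ge1$, so that $d_{i+1}=d_i^2$. Let $H_i$ be the span of $(e_g)_{g\in E_i}$.

In $H_i$ we fix $d_i+1$ orthonormal bases, with all coordinates of modulus $d_i^{-1/2}$, such that two vectors from different bases have scalar product at most $d_i^{-1/4}$ in modulus. To get each basis, multiply the coordinates of the Walsh basis by independent random signs. A given scalar product is too large with probability at most $2\exp(-\sqrt{d_i}/2)$, and there are at most $2d_i^4$ of them.

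List the vectors of the first $d_i$ bases as $(u_g)_{g\in E_{i+1}}$, and those of the last basis as $(p_g)_{g\in E_i}$. Put
$$z_g^\pm=\frac{u_g\pm e_g}{\sqrt2},\qquad\mathcal G_i=\{z_g^+;\ g\in E_{i+1}\},\qquad\Theta_i=\Gamma(\mathcal G_i,\,i^4,\,2^{i+10}).$$
The map $\Theta_i$ is $\kappa_i$-symmetric with $\kappa_i=i^42^{-i-9}$, and $\sum\kappa_i=150/512<1/2$. By the Proposition,
$$\|p\|\le1\ \text{ and }\ [p]_{\mathcal G_i}\le d_i^{-1/4}\quad\text{imply}\quad\|\Theta_ip\|\le1.\tag{4}$$

The second series rests on the theorem of Odell and Schlumprecht. A subset of $S(\ell_2)$ is *asymptotic* if it is at distance zero from every infinite dimensional subspace. The next lemma is proved in [OS], section 3, after passing to a subsequence of their sets. The estimate on absolute values is also recalled in [M].

**Lemma 1.** *For every $\varepsilon>0$ there are asymptotic sets $C_1,C_2,\dots\subset S(\ell_2)$ such that $\langle|c|,|c'|\rangle\le\varepsilon$ whenever $c\in C_m$, $c'\in C_{m'}$ and $m\ne m'$.*

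A *block couple* is a pair of sequences $x_i\in S(\ell_2)$, $w_i\in B(\ell_2)$ such that $x_i$ and $w_i$ are supported in a finite interval $I_i$, the intervals $I_i$ being successive. Here is the form in which we use Maurey's idea.

**Lemma 2.** *For every $\varepsilon\in(0,1]$ there are sets $A_1,A_2,\dots\subset B(\ell_2)$ such that $|\langle v,v'\rangle|\le\varepsilon$ whenever $v\in A_m$, $v'\in A_{m'}$ and $m\ne m'$, and with the following property. For every block couple and every $m$, there is $a\in c_{00}$ of norm one such that both $\sum a_ix_i$ and $\sum a_iw_i$ belong to $A_m$.*

Proof: take the sets $C_m$ of Lemma 1 for $\eta=\varepsilon/7$. Let $A_m$ consist of the vectors $v\in B(\ell_2)$ such that $|v|\le2|c|+r$ for some $c\in C_m$ and some $r\ge0$ with $\|r\|\le\eta$. For $v\in A_m$ and $v'\in A_{m'}$ with $m\neq m'$ we get $\langle|c|,|v'|\rangle\le3\eta$, hence $\langle|v|,|v'|\rangle\le7\eta$.

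Given a block couple, put $h_i=(x_i^2+w_i^2)^{1/2}$, so that $1\le\|h_i\|\le\sqrt2$. Since $C_m$ is asymptotic, some finite sum $h=\sum b_ih_i$ lies within $\eta/2$ of a vector $c\in C_m$. Then $\|b\|\ge\|h\|/\sqrt2\ge1/2$. With $a=b/\|b\|$, both $|\sum a_ix_i|$ and $|\sum a_iw_i|$ are bounded by $2|h|\le2|c|+2|h-c|$. This proves Lemma 2.

Put $M_k=k!$ and $n_0=1$. For $k\ge1$ choose successively integers $\mu_k$, $n_k>n_{k-1}$ and $i_k$, with $(i_k)$ increasing, such that
$$\frac{2M_k}{\mu_k}\le\frac{2^{-k-1}}{\sqrt{n_{k-1}}},\qquad n_k\ge4M_k^4\,4^{\mu_k},\qquad\sum_{i\ge i_k}\kappa_i\le\frac1{\sqrt{n_k}},\qquad i_k\ge M_1+\dots+M_k .$$
Let $N_k=\max E_{i_k}$, and fix an injection $\sigma$ from the finite sequences of positive integers into the even positive integers.

For a given $k$, write $n=n_k$ and take the sets $A_m$ of Lemma 2 for $\varepsilon=n^{-2}$. Fix a map $\pi:S(\ell_2)\to\mathbb N$ whose fibres have diameter at most $n^{-2}$. A sequence $z_1,\dots,z_n$ of successive unit vectors of $c_{00}$, supported after $N_k$, is *special*, with *types* $m_1,\dots,m_n$, if $z_t\in A_{m_t}$ for each $t$, the type $m_1$ is odd, and
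$$m_{t+1}=\sigma\big(m_1,\pi(z_1),\dots,\pi(z_t)\big)\qquad(t<n).$$
For two special sequences, an equality $m_t=m'_u$ forces $t=u$, $m_1=m_1'$, and $\pi(z_l)=\pi(z'_l)$ for all $l<t$.

Let $\mathcal D_k$ be the set of all vectors $n^{-1/2}(z_1+\dots+z_n)$ coming from special sequences, and let $\Omega_k=\Gamma(\mathcal D_k,M_k,\mu_k)$. By the choice of $n_k$,
$$\|p\|\le1\ \text{ and }\ [p]_{\mathcal D_k}\le2n_k^{-1/2}\quad\text{imply}\quad\|\Omega_kp\|\le1.\tag{5}$$
Finally we set
$$\Omega=\sum_{i\ge1}\Theta_i+\sum_{k\ge1}\Omega_k,\qquad Z=Z(\Omega).$$
At each point of $c_{00}$ only finitely many terms are nonzero, and the symmetry constants add up to at most $1$.

For vectors $v^1,\dots,v^n$ and signs $\theta\in\{-1,1\}^n$ we write $v_\theta=n^{-1/2}\sum_s\theta_sv^s$. We denote by $\|\cdot\|_{\rm av}$ the quadratic mean over $\theta$ of the norm. Put $D_k=9+2\sum_{l<k}M_l$, and observe that $D_k/M_k\to0$.

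**Lemma 3.** *Let $(x_i,w_i)$ be a block couple supported after $N_k$, with $\langle x_i,w_i\rangle=0$ for all $i$, and let $W$ be the linear map sending $x_i$ to $w_i$. Put $n=n_k$. There are successive unit vectors $z^1,\dots,z^n$ in the span of $(x_i)$ such that, for any $R\ge1$ and any lifts $\zeta^s$ of $z^s$ and $\tau^s$ of $Wz^s$ of norm at most $R$,*
$$\|\zeta_\theta-M_k\,jz_\theta\|_{\rm av}\le RD_k,\qquad\|\tau_\theta\|_{\rm av}\le RD_k.$$

Proof: apply Lemma 2 repeatedly to tails of the couple. We obtain, one after the other, $n$ special sequences $(z^s_t)_{t\le n}$, $s=1,\dots,n$, made of successive blocks of $(x_i)$. We give them first types $m_1^s=2s-1$, and we require that $Wz_t^s$, as well as $z_t^s$, belong to $A_{m_t^s}$. The $n^2$ types $m_t^s$ are distinct. Let $z^s=n^{-1/2}\sum_tz_t^s\in\mathcal D_k$.

Consider any $z'=n^{-1/2}\sum_uz'_u$ in $\mathcal D_k$, with types $m'_u$. Let $p$ be $z_\theta$ or $Wz_\theta$. Then $\langle p,z'\rangle$ is $n^{-3/2}$ times a signed sum of $n^3$ scalar products. At most $n$ of these involve equal types, and the others are bounded by $n^{-2}$. Hence $|\langle p,z'\rangle|\le2n^{-1/2}$.

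Now let $p=Wz^s$. Equal types occur only for pairs $(t,t)$. If $t$ is such an index and is not the largest one, then $\|z_t^s-z_t'\|\le n^{-2}$. Since $\langle Wz_t^s,z_t^s\rangle=0$, we get $|\langle Wz_t^s,z'_t\rangle|\le n^{-2}$. So all but one of the $n^2$ scalar products are bounded by $n^{-2}$, and $|\langle p,z'\rangle|\le2/n$. By (5),
$$\|\Omega_kz_\theta\|\le1,\qquad\|\Omega_kWz_\theta\|\le1,\qquad\|\Omega_kWz^s\|\le1,\qquad\text{while }\ \Omega_kz^s=M_kz^s.\tag{6}$$

Next let $v^1,\dots,v^n\in c_{00}$ be disjointly supported after $N_k$, with lifts $\xi^s=(\Omega v^s+b^s,v^s)$ of norm at most $R$. For a map $\Gamma$ put
$$\Delta_\theta(\Gamma)=n^{-1/2}\sum_s\theta_s\Gamma v^s-\Gamma v_\theta .$$
Then
$$\xi_\theta=(\Omega v_\theta,v_\theta)+j\big(b_\theta+\Delta_\theta(\Omega)\big).$$
The first term has norm at most $R$. By (2) and the parallelogram law, $\|b_\theta\|_{\rm av}\le2R$. In the same way $\|\Delta_\theta(\Omega_l)\|_{\rm av}\le2M_lR$, which we use for $l<k$.

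The maps $\Theta_i$ with $i<i_k$ vanish on the vectors considered. The sum $\Gamma$ of the remaining $\Theta_i$ and of the $\Omega_l$ with $l>k$ is $2n^{-1/2}$-symmetric, so (1) gives $\|\Delta_\theta(\Gamma)\|\le4R$. Altogether
$$\|\xi_\theta-j\Delta_\theta(\Omega_k)\|_{\rm av}\le R(D_k-2).$$
Take $v^s=z^s$, then $v^s=Wz^s$, and use (6). This proves Lemma 3.

We can already prove (i). Suppose that $q$ is an isomorphism on some infinite dimensional subspace. By the usual perturbation argument there are a normalized block sequence $(x_i)$ and a bounded operator $L$ from its span to $Z$ with $qLx=x$. Apply Lemma 3 to a tail of $(x_i)$, with $w_i=0$ and $\zeta^s=Lz^s$. Since $\|\zeta_\theta\|\le\|L\|$ and $\|z_\theta\|=1$, we obtain $M_k\le\|L\|(1+D_k)$. This is false for large $k$.

An operator on $Z$ need not preserve $j\ell_2$, so it need not induce an operator on the quotient. The next lemma provides a substitute.

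**Lemma 4.** *Let $V:Z\to\ell_2$ be an operator with $Vj$ compact. Every normalized block sequence in $\ell_2$ has a subsequence $(x_i)$, with weakly null lifts $\xi_i$ of norm at most $2$, such that every finite sum $x=\sum_{i\ge r}a_ix_i$ in $B(\ell_2)$ has a lift $\zeta$ satisfying*
$$\|\zeta\|\le2,\qquad\Big\|V\zeta-\sum_ia_iV\xi_i\Big\|\le2^{-r}.$$

Proof: for every weak neighbourhood $U$ of $0$ in $Z$, there is an integer $N(U)$ such that each $x\in B(\ell_2)$ supported after $N(U)$ has a lift in $U\cap2B(Z)$. Otherwise we could take a weakly null sequence of counterexamples, lift it into $B(Z)$, and pass to a weakly convergent subsequence. The limit lies in $\ker q$, and subtracting it gives a contradiction.

Choose decreasing absolutely convex weak neighbourhoods $U_i$ of $0$ whose traces on $2B(Z)$ form a neighbourhood basis of $0$. Since $Vj$ is compact, we may also require that $\|Vjh\|\le2^{-i-1}$ whenever $\|h\|\le6$ and $jh\in3U_i$. Take $x_i$ supported after $N(U_i)$, with a lift $\xi_i\in U_i\cap2B(Z)$.

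Given $x$, lift each tail $\sum_{l\ge i}a_lx_l$ to a vector $\zeta_i\in U_i\cap2B(Z)$, with $\zeta_i=0$ for large $i$. Then $\zeta_i-a_i\xi_i-\zeta_{i+1}$ lies in $j\ell_2\cap3U_i$ and has norm at most $6$. Apply $V$ and sum over $i\ge r$. The vector $\zeta=\zeta_r$ has the required property, and Lemma 4 is proved.

We turn to (ii). Let $T$ be an operator on $Z$. By (i) the operator $qTj$ on $\ell_2$ is strictly singular, hence compact. Starting from any normalized block sequence, apply Lemma 4 to $V=qT$. Then pass to a further subsequence for which
$$\lambda=\lim_i\langle x_i,qT\xi_i\rangle\tag{7}$$
exists. We claim that $(T-\lambda I)jx_i\to0$.

Suppose not, and let $S$ be a positive multiple of $T-\lambda I$ with $\|S\|\le1/2$. Since $qSjx_i\to0$, a subsequence of $(Sjx_i)$ is a small perturbation of a seminormalized weakly null sequence in $j\ell_2$. So we may assume that, for some $c>0$,
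$$\|Sjx\|\ge c\|x\|\qquad\text{for all }x\text{ in the span of }(x_i).$$
The vectors $qS\xi_i$ lie in $B(\ell_2)$, tend weakly to $0$, and satisfy $\langle x_i,qS\xi_i\rangle\to0$. After one more extraction we find $(w_i)$ such that $(x_i,w_i)$ is a block couple, $\langle x_i,w_i\rangle=0$, and $\sum\|qS\xi_i-w_i\|<\infty$. Let $W$ send $x_i$ to $w_i$.

Fix $k$ and put $n=n_k$. The estimate of Lemma 4 is unchanged when a multiple of $q$ is added to $V$. Hence, if $r$ is large enough, every unit vector $x$ in the span of $(x_i)_{i\ge r}$ has a lift $\zeta$ with
$$\|\zeta\|\le2,\qquad\|qS\zeta-Wx\|\le n^{-1/2}.$$
We also take $r$ so large that this tail of the couple is supported after $N_k$. Let $z^1,\dots,z^n$ be given by Lemma 3 in this tail, and let $\zeta^s$ be such lifts. Then $Wz^s$ has a lift $\tau^s$ with $\|\tau^s-S\zeta^s\|\le n^{-1/2}$. Thus $\|\tau^s\|\le2$ and $\|\tau_\theta-S\zeta_\theta\|\le1$. Lemma 3 with $R=2$ gives
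$$cM_k\le\|M_kSjz_\theta\|_{\rm av}\le\tfrac12\|\zeta_\theta-M_kjz_\theta\|_{\rm av}+1+\|\tau_\theta\|_{\rm av}\le3D_k+1.$$
This is false for large $k$, and the claim is proved.

The scalar $\lambda$ does not depend on the sequence. Indeed, suppose $(T-\lambda I)jx_i\to0$ and $(T-\lambda'I)jx_i'\to0$. We may assume that $x_1,x_1',x_2,x_2',\dots$ are successive. The claim, applied to $(x_i+x_i')/\sqrt2$, gives a scalar $\lambda''$ with
$$(\lambda-\lambda'')x_i+(\lambda'-\lambda'')x_i'\to0$$
along a subsequence. Therefore $\lambda=\lambda'$. So every normalized block sequence has a subsequence on which $(T-\lambda I)j$ tends to $0$, and this operator is compact.

Let $T^+$ be the adjoint of $T$ for $\omega$. By what precedes, $(T^+-\nu I)j$ is compact for some scalar $\nu$. Since
$$\langle y,q(T-\nu I)\xi\rangle=\omega\big((T^+-\nu I)jy,\xi\big),$$
the operator $q(T-\nu I)$ is compact. As $(\xi_i)$ is weakly null, (7) gives $\nu=\lambda$. This proves (ii).

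It remains to prove (iii). From now on $C$ denotes absolute constants. On $H_i\oplus H_{i+1}$, the only terms of $\Omega$ that can be nonzero are $\Theta_{i-1},\Theta_i,\Theta_{i+1}$ (with $\Theta_0=0$) and the $\Omega_k$ with $i_k\le i$. The latter contribute at most $i\|x\|$ at a point $x$. Hence $\|(0,x)\|\le Ci^4\|x\|$ on this subspace.

For $g,g'\in E_{i+1}$ we have
$$2\langle z_g^-,z_{g'}^+\rangle=\langle u_g,u_{g'}\rangle-\langle e_g,e_{g'}\rangle,$$
which vanishes when $g=g'$. So (4) gives $\|\Theta_iz_g^-\|\le1$. By the choice of the bases, (4) also bounds by $1$ the values of $\Theta_{i-1}$ and $\Theta_{i+1}$ at $z_g^\pm$. It does the same for $\Theta_{i-1}$ and $\Theta_i$ at $p_f$, $f\in E_i$, while $\Theta_{i+1}p_f=0$. Since $\Theta_iz_g^+=i^4z_g^+$, we conclude that
$$\|(i^4z_g^+,z_g^+)\|,\quad\|(0,z_g^-)\|,\quad\|(0,p_f)\|\ \le\ i+4\qquad(g\in E_{i+1},\ f\in E_i).\tag{8}$$

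For a bilinear form $b$ on $c_{00}$, let $\mathrm{tr}_i\,b$ be the mean of $b(e,e)$ over an orthonormal basis of $H_i$. It does not depend on the basis. Let $\|b\|_i$ be the norm of $b$ on $H_i\oplus H_{i+1}$. We claim that
$$\Big|\frac2{d_{i+1}}\sum_{g\in E_{i+1}}b(z_g^+,z_g^-)-(\mathrm{tr}_i\,b-\mathrm{tr}_{i+1}\,b)\Big|\le2d_i^{-1/2}\|b\|_i.\tag{9}$$
The means of $b(u_g,u_g)$ and $b(e_g,e_g)$ are the two traces. For the cross terms, define $U:H_{i+1}\to H_i$ by $Ue_g=u_g$. The $u_g$ form $d_i$ orthonormal bases, so $UU^*=d_iI$, and
$$\frac1{d_{i+1}}\Big|\sum_{g\in E_{i+1}}b(e_g,u_g)\Big|=\frac1{d_i^2}\Big|\sum_{f\in E_i}b(U^*e_f,e_f)\Big|\le d_i^{-1/2}\|b\|_i.$$
The other cross term is treated in the same way, and (9) follows.

For an operator $T$ on $Z$ put
$$\alpha_T(x,x')=\omega\big(T(x,0),(0,x')\big),\qquad\beta_T(x,x')=\omega\big(T(0,x),(0,x')\big).$$
Apply (9) to $b=i^4\alpha_T+\beta_T$, for which $\|b\|_i\le Ci^8\|T\|$. By (8),
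$$|b(z_g^+,z_g^-)|=\big|\omega\big(T(i^4z_g^+,z_g^+),(0,z_g^-)\big)\big|\le Ci^2\|T\|.$$
Computing the traces of $\beta_T$ in the bases $(p_f)$ and using (8) again, we see that $|\mathrm{tr}_i\beta_T|$ and $|\mathrm{tr}_{i+1}\beta_T|$ are at most $Ci^2\|T\|$. Therefore
$$|\mathrm{tr}_i\,\alpha_T-\mathrm{tr}_{i+1}\,\alpha_T|\le Ci^{-2}\|T\|.$$
Thus $\varphi(T)=\lim_i\mathrm{tr}_i\,\alpha_T$ is a bounded linear functional of $T$, and
$$|\varphi(T)-\mathrm{tr}_i\,\alpha_T|\le C\|T\|/i .$$

If $T\xi=\psi(\xi)\,(y,x)$ with $\psi\in Z^*$ and $(y,x)\in\ell_2\times c_{00}$, then $|\mathrm{tr}_i\,\alpha_T|\le\|\psi\|\,\|y\|/d_i$. By linearity and density, $\varphi$ vanishes on all finite rank operators. Hence $|\mathrm{tr}_i\,\alpha_T|\le C/i$ for every finite rank contraction $T$.

On the other hand $\mathrm{tr}_i\,\alpha_I=1$, and $T\mapsto\mathrm{tr}_i\,\alpha_T$ is continuous for the strong operator topology. So the identity is not a strong limit of finite rank contractions. By Grothendieck's theorem ([LT], 1.e.15), a separable reflexive space with the approximation property has the metric approximation property. Therefore $Z$ fails the approximation property, and the proof of Theorem 2 is complete.

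We close with a few comments and questions. One cannot replace "strictly singular" by "compact" in Theorem 1, because of the operator $jq$. However, the product of two strictly singular operators on $Z$ is compact. By (ii), the first sends a weakly null sequence to a sequence whose distance to $j\ell_2$ tends to $0$, and the second sends that sequence to a norm null one. Is every strictly singular operator on $Z$ a compact perturbation of some $jAq$, with $A$ an operator on $\ell_2$?

The form $\omega$ is symplectic, so $Z$ is a symplectic Banach space without complex structure. The complexification of $Z$ gives Theorem 1 for complex scalars.

Properties (i) and (ii) are also compatible with a basis. Omit the maps $\Theta_i$, and enlarge each $\mathcal D_k$ by the vectors $Qz$, where $z\in\mathcal D_k$ and $Q$ is a projection onto an initial interval of coordinates. The sets $A_m$ are stable under $Q$. So Lemma 3 holds as before, with $3/n$ in place of $2/n$ for the estimate on $Wz^s$. Since now $QK\subset K$, inequality (3) gives
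$$|\langle QP_tx,y\rangle-\langle Qx,P_ty\rangle|\le\gamma_t(x)+\gamma_t(y),$$
hence $|\langle Q\Omega x,y\rangle-\langle Qx,\Omega y\rangle|\le\|x\|\,\|y\|$. The projections $(y,x)\mapsto(Qy,Qx)$ are then uniformly bounded. They define a Schauder decomposition into planes, and so the space has a basis.

Our example is built for its purpose and says nothing about the operators on $Z_2$. It would be interesting to know whether a twisted Hilbert space defined by a centralizer can have an infinite dimensional indecomposable subspace.
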